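# Tight Bounds on the Competitive Overhead of Collective Tree Exploration

Claude

*Autonomous unpublished manuscript*

**Abstract.** A team of $k$ robots must traverse every edge of an unknown tree with $n$ nodes and depth $D$, moving in synchronous rounds. About $2n/k$ rounds are unavoidable, and the best known guarantee is $2n/k+O(D\log^2k)$. We give a deterministic algorithm that runs in
$$2n/k+O\big(D\log k\,\log\min\{k,D\}\big)$$
rounds. We prove that this overhead is optimal for every large $k$ and every $D\ge3$, even among randomized algorithms. The same algorithm also has overhead $O\big(D\log^{3/2}k\,\sqrt{\log(2+n/(kD))}\big)$, and for deep trees we give a matching deterministic lower bound. The algorithm plays a version of the tree-mining game in which many leaves grow at once.

## 1 Introduction

Collective tree exploration, introduced by Fraigniaud, Gąsieniec, Kowalski and Pelc [FGKP06], asks how well depth-first search can be parallelized. The robots start at the root of an unknown tree. In each round, every robot crosses one edge or stays put. The edges at a node are revealed when that node is first visited, and communication is free. The robots must traverse all edges and return to the root.

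### 1.1 Main result

Cosson [Cos24] gave the first guarantee of the form $2n/k+f(k,D)$ with $f$ linear in $D$, namely $f(k,D)=O(k^{\log_2k-1}D)$. We show that the best possible function is
$$f(k,D)=\Theta\big(D\log k\,\log\min\{k,D\}\big),$$
with or without randomization. We also show that the overhead is smaller when $n/(kD)$ is not too large, and we determine by how much for deterministic algorithms on deep trees.

### 1.2 Competitive analysis of collective tree exploration

The offline optimum lies between $2(n-1)/k$ and $2n/k+2D+1$; for the upper bound, cut an Euler tour into $k$ pieces. An online algorithm can be compared with it multiplicatively, through the *competitive ratio*, or additively, through the *competitive overhead*. The additive viewpoint goes back to Brass et al. [BCGX11]. Table 1 summarizes the progress on it.

| | Upper bound | Lower bound |
|---|---|---|
| [CMV23] | $D^2\log k$ | |
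| [Cos24] | $k^{\log_2k-1}D$ | $D\log k$ (asynchronous, locally-greedy) |
| [CM24] | $kD$ | |
| [CM25] | | $D\log^2k$ (asynchronous, large $D$) |
| [CM26] | $D\log^2k$ | |
| This work | $D\log k\log\min\{k,D\}$ | $D\log k\log\min\{k,D\}$ (synchronous, randomized) |

*Table 1: Competitive overhead, up to constant factors.*

The closest work is that of Cosson and Massoulié [CM26]. Their bound is optimal for large $D$ when an adversary schedules the robots. In the synchronous model, the known lower bound was $\Omega(\log k/\log\log k)$ on the competitive ratio [DLS07, DMNSS16].

We use several earlier ideas:

- locally-greedy algorithms and the tree-mining game [Cos24], and its version with edge lengths [CM24];
- the power regularizer, its rounding rule, and the treatment of deletions as elongations [CM26];
- races between randomly advancing copies of an instance cut into chunks, from Bubeck, Coester and Rabani [BCR23];
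- hiding the way forward among many dead ends [DLS07].

The new ingredients of the upper bound are the simultaneous elongation of many leaves and a scale-by-scale martingale estimate of the resulting movement. All proofs are included.

### 1.3 Notations and definitions

We assume $k\ge2$ and $D\ge1$. The subtree rooted at $u$ is $T_u$. The number of rounds used by algorithm $\mathcal A$ on $T$ is $\mathtt{Runtime}(\mathcal A,k,T)$. The letters $c,C$ denote positive absolute constants that may change between occurrences. For randomized algorithms, the tree is fixed before the coins are tossed.

### 1.4 Preliminaries

**Theorem 1.1 (Competitive overhead).** *There is a deterministic algorithm $\mathcal A$, which knows neither $n$ nor $D$, such that on every tree*
$$\mathtt{Runtime}(\mathcal A,k,T)\le\frac{2n}k+O\Big(D\ln k\,\sqrt{s\min\{s,y\}}\Big),$$
*where $s=\ln(2\min\{k,D\})$ and $y=\ln\big(2+\frac n{kD\sqrt s\ln k}\big)$.*

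This is never worse than [CM26]. It is asymptotically better whenever $D=k^{o(1)}$ or $n/(kD)\le k^{o(1)}$. As a by-product, the competitive ratio of $\mathcal A$ is $O(\log^{3/2}k)$.

**Theorem 1.2 (Optimality in $k$ and $D$).** *Let $k$ be large enough and $D\ge3$. For every randomized algorithm $\mathcal A$, some tree $T$ of depth $D$ satisfies*
$$\mathbb E\,\mathtt{Runtime}(\mathcal A,k,T)\ge\frac{2n}k+cD\ln k\,\ln\min\{k,D\}.$$

**Theorem 1.3 (Optimality in $n$).** *Let $k$ be large enough, let $\nu\ge\ln^{3/2}k$, and let $D$ be large enough in terms of $k$ and $\nu$. For every deterministic algorithm $\mathcal A$, some tree $T$ of depth at most $D$ with $n\le\nu kD$ nodes satisfies*
$$\mathtt{Runtime}(\mathcal A,k,T)\ge\frac{2n}k+cD\ln^{3/2}k\,\sqrt{\min\big\{\ln k,\ \ln(2+\nu/\ln^{3/2}k)\big\}}.$$

Both lower bounds match Theorem 1.1. We do not prove tightness when $n$ and $D$ are both restricted. We also leave open whether Theorem 1.3 holds for randomized algorithms.

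### 1.5 Paper outline

Section 2 analyzes the game, and Section 3 derives Theorem 1.1 from it. Section 4 proves the lower bounds. Appendix A contains two probabilistic estimates.

## 2 The tree-mining game

### 2.1 Game description

Set $w=\lceil\ln 6k\rceil$ and $\delta=1/(2k)$.

**The board.** The board is a rooted tree in which the edge above $u$ has length $d_u$. The root also has an edge above it. Each leaf is *live* or *dead*. There are $k$ miners on the leaves, of which $a_u$ are in the subtree of $u$. Initially the root is a live leaf of length $1$.

**Adversary.** At each turn, the adversary declares $I\ge1$ miners *idle*. A leaf that carries an idle miner is *ready*.

**Player.** The player then performs one of four operations.

- *Transfer.* Move an idle miner from a leaf with at least two miners to another leaf.
- *Removal.* Move the only miner of a ready leaf to another leaf. Erase the emptied leaf and every ancestor left without a leaf below it.
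- *Split.* Pick a ready live leaf $\ell$ with $d_\ell=1$. The adversary chooses $0\le m\le a_\ell-1$. If $m=0$, the leaf becomes dead. Otherwise it gets $m$ live children of length $\delta$, among which the adversary distributes its miners, and $d_\ell$ becomes $1-\delta m^{-1/w}$.
- *Elongation.* Lengthen every ready leaf by $\delta/w$. This is allowed only if no split is available.

Live leaves thus have length at most $1$, and internal vertices have length in $[1/2,1]$. The game ends when no live leaf remains.

**Cost.** A transfer or removal costs the distance travelled by the miner. A split costs $k\delta$. An elongation costs $\delta/w$ for each miner on a ready leaf.

Write $\sigma(G)=\min\{w,\ln(eG)\}$.

**Theorem 2.1.** *The player has a strategy and a nondecreasing function $G\ge1$ of the board with the following properties. Suppose no vertex is ever more than $D$ edges below the root. Then $G\le D+1$ while a live leaf exists, and an elongation raises $G$ by at most $1$. The game ends after finitely many turns, at total cost*
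$$O(kw)\Big(D+\int\sqrt{\sigma(G)\min\{\sigma(G),\ln(ek/I)\}}\;dG\Big),$$
*where the integral runs over the elongations.*

### 2.2 Tree-mining with fractional miners

Define from the leaves upwards
$$h_\ell=0,\qquad g_u=d_u+h_u,\qquad h_u=\Big(\sum_{v\text{ child of }u}g_v^{-w}\Big)^{-1/w},\qquad G=g_{\rm root}.$$
A random path from the root steps from $u$ to its child $v$ with probability $\pi_v=(h_u/g_v)^w$. Let $x_u$ be the probability that it visits $u$, and let $z_u=kx_u$. This is the minimizer of the regularizer $\sum_ud_ux_u^{1+1/w}$ of [CM26], though we only use the formulas.

Since $h_u\le g_v$, we have $G\le D+1$ while a live leaf exists. A split changes neither $G$ nor the mass $x_u$ of any existing vertex.

Let $P_u=x_u^{1/w}h_u$. For a child $v$ of $u$,
$$P_u=x_v^{1/w}g_v=d_vx_v^{1/w}+P_v.\tag{1}$$

Now let a set $S$ of leaves grow at unit rate, and put $M_u=x_u^{1/w}\dot g_u$. Differentiating the definition of $h_u$ gives $\dot h_u/h_u=\sum_v\pi_v\dot g_v/g_v$. With (1), this becomes
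$$M_u=\sum_v\pi_vM_v,\qquad \frac{\dot\pi_v}{\pi_v}=w\,\frac{M_u-M_v}{P_u}.\tag{2}$$
So $M$ is a $[0,1]$-valued martingale along the random path, and
$$\dot G=M_{\rm root}=\sum_{\ell\in S}x_\ell^{1+1/w}.\tag{3}$$

For $p>0$, let $M(p)$ be the value of $M$ at the first vertex $v$ of the path with $P_v<p$. Summing (2) along the path to that vertex gives
$$\frac{\dot x_v}{x_v}=w\int_p^\infty\big(M(q)-M(p)\big)\frac{dq}{q^2}.\tag{4}$$
Two consequences will be used.

- Leaves outside $S$ do not lose mass, and $\dot x_\ell/x_\ell\ge-w/d_\ell$ for $\ell\in S$.
- If $S=\{\ell\}$, then $M$ is nondecreasing along the path to $\ell$, so no ancestor of $\ell$ gains mass.

**Lemma 2.2.** *Let $\Delta_l=\mathbb E|M(2^{l+1})-M(2^l)|$ and $\Delta=\sum_{l\in\mathbb Z}\Delta_l$. Then*
$$\sum_vd_vx_v^{1/w}|\dot x_v|\le4w\Delta .$$
*If every leaf has mass at least $1/(6k)$, then $\Delta\le C\dot G\sqrt{\sigma(G)\min\{\sigma(G),\ln(1/\dot G)\}}$.*

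*Proof.* By (1), a non-root vertex $v$ on the path is selected by an interval of values of $p$ of length $d_vx_v^{1/w}$. By (4), the sum is therefore at most
$$w\int_0^\infty\!\!\int_p^\infty\mathbb E|M(q)-M(p)|\,\frac{dq}{q^2}\,dp .$$
Take $p\le q$ with $p\in[2^i,2^{i+1})$ and $q\in[2^j,2^{j+1})$. By conditional Jensen, $M(p)$ and $M(q)$ are each within $\sum_{l=i}^j\Delta_l$ of $M(2^{j+1})$ in $L^1$. The double integral is thus at most $\sum_{i\le l\le j}2^{i-j}\Delta_l=4\Delta$.

For the second claim, keep only the root, the leaves, and the vertices whose $P$-value lies in a different dyadic range from that of their parent. Then $\Delta$ is the expected total variation of $M$ on this contracted tree.

All masses satisfy $x^{1/w}\ge1/e$. By (1), every internal vertex of a path except the last has $1/(2e)\le P_u\le G$. A contracted path therefore has $O(\ln(eG))$ internal vertices. Lemma A.1 now gives
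$$\Delta\le C\dot G\sqrt{\sigma(G)\ln(1/\dot G)}\qquad\text{and}\qquad\Delta\le C\dot G\ln(eG).$$
Since $\ln(1/\dot G)\le w+1$ by (3), the claim follows. ∎

### 2.3 Tree-mining with $k$ miners

The player applies the first rule whose condition holds.

1. **A ready leaf $\ell$ has $a_\ell-z_\ell\ge3/2$.** Climb to the first ancestor $u$ with $a_u-z_u<3/2$. Then descend to a leaf through vertices with $a-z<0$, and transfer an idle miner from $\ell$ to that leaf.
2. **A ready leaf $\ell$ has $z_\ell\le1/2$.** Remove it. Send its miner to any leaf below its lowest surviving ancestor.
3. **A split is available.** Split.
4. **Otherwise.** Elongate.

Rule 1 is well defined because $a-z$ vanishes at the root and is additive over children. In rule 2, we have $a_\ell=1$ and $\ell$ is not the only leaf. In rules 3 and 4, every ready leaf satisfies
$$z_\ell>1/2,\qquad a_\ell<z_\ell+3/2<4z_\ell.\tag{5}$$

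**Lemma 2.3.** *At all times, every leaf has $z_\ell\ge1/6$.*

*Proof.* In a split, $m<z_\ell+1/2<2z_\ell$, so each child gets more than $1/2$. In an elongation, $d_\ell\ge\delta$, so a ready leaf loses at most a factor $e$ and other leaves lose nothing. A removal is the limit of growing the removed leaf alone to infinite length, which does not decrease the other leaves' masses. ∎

The same description of removals shows that $G$ is nondecreasing. By Lemma 2.3 and (1), every leaf $\ell$ below $u$ satisfies
$$P_u\le\operatorname{dist}(u,\ell)\le eP_u.\tag{6}$$

*Proof of Theorem 2.1.* By (3), $\dot G\le1$ during an elongation. Call $k\int\sum_vd_v|\dot x_v|$ the *fractional movement*. During a removal, we count only surviving edges in this sum.

*Elongations and splits.* During an elongation, (5) and the previous proof give $a_\ell\le4ez_\ell$ on ready leaves. By (3),
$$I\le\sum_{\ell\text{ ready}}a_\ell\le4e^2k\,\dot G.$$
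So elongations cost $O(kD)$ in total, are finite in number, and add total length $O(kD)$. By Lemma 2.2, their fractional movement is within the bound of the theorem.

Every split leaf other than the root was first elongated by at least $1/2$. Hence there are $O(kD)$ splits, and their total cost and added length are $O(kD)$.

*Removals.* Suppose a removal erases a chain of length $g$ that hangs from $u$, starts at the child $v$ and ends at $\ell$. The miner travels at most $(1+e)g$, by (6).

Grow $\ell$ alone to infinite length. At each vertex of the path to $\ell$, the martingale $M$ contributes $2(1-\pi)\dot G$ to its expected variation, where $\pi$ is the probability of the next step towards $\ell$. Thus
$$\Delta\le\big(2\ln(1/x_u)+2\big)\dot G\le Cw\dot G.$$

Initially $x_\ell\le1/(2k)$, so $\pi_v\le3/4$ by Lemma 2.3. Over the whole process, $h_u$ is multiplied by $(1-\pi_v)^{-1/w}$, so it increases by at most $Cg\pi_v/w$. Moreover $\dot G=x_uM_u\le x_u\dot h_u$, and $x_u$ does not increase. Hence $G$ increases by at most $Cg/(kw)$.

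By Lemma 2.2, the fractional movement of this removal is $O(wg)$. The erased lengths sum to $O(kD)$, so all removals together have cost $O(kD)$ and fractional movement $O(kwD)$.

*Transfers.* Let $\Psi=\sum_ud_u(a_u-z_u-1)^+$, which is initially zero. The total increase of $\Psi$ is at most the fractional movement plus the costs of the other three operations.

A transfer lowers $\Psi$ by at least half the distance climbed, and its descent does not raise $\Psi$. By (6), the descent is at most $e$ times as long as the climb. So transfers are finite in number, and their cost is at most $2(1+e)$ times the total increase of $\Psi$. ∎

## 3 From Collective Tree Exploration to Tree-Mining

### 3.1 Locally-greedy exploration algorithms

As in [Cos24], each robot has a visited node as its *target*. Within a round, the robots are handled one at a time. A robot takes an untraversed edge if one is adjacent, and otherwise steps towards its target. It is *idle* if it can do neither and has not yet moved in the round. We use two facts from [Cos24].

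**(F1)** If $u$ has been visited and $T_u$ contains no robot, then all edges of $T_u$ have been traversed.

Indeed, the last robot to leave $T_u$ saw no untraversed edge at $u$, and induction applies to the children of $u$.

**(F2)** The total number of moves is at most $2n$ plus the total distance travelled by the targets.

Indeed, a robot's distance to its target rises by one on a new edge and falls by one on any other move.

### 3.2 Collective Tree Exploration via Tree-Mining

The board is a subtree of the explored tree, and the miners are the robots. A robot assigned to leaf $\ell$ targets $\ell$ if $d_\ell\ge1$, and targets the parent of $\ell$ otherwise. Round $t$ repeats the following steps.

1. Move the robots that have not moved in this round and can move, until only idle ones remain. Let $I$ be their number.
2. If $I\le\varepsilon k$, where $\varepsilon=\min\{1/2,\ (wG\sqrt{\sigma(G)}/t)^2\}$, end the round.
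3. Otherwise, play one turn of the game with these idle miners.

When $\ell$ is split, its board children are those children $v$ for which $T_v$ contains a robot. Robots in $T_v$ are assigned to $v$, and the other robots of $\ell$ are distributed arbitrarily. When the game ends, all robots walk to the root.

**Lemma 3.1.** *At every turn:*

1. *every untraversed edge lies in $T_\ell$ for some live leaf $\ell$;*
2. *for every leaf $\ell$, each robot in $T_\ell$ is assigned to $\ell$.*

*In particular, all splits are legal, and the tree is explored when the game ends.*

*Proof.* We argue by induction. A robot enters $T_\ell$ only if it targets $\ell$. A robot reassigned away from $\ell$ is idle, so if it stands at $\ell$, it steps out of $T_\ell$ before the next turn. Splits also respect (2).

When $\ell$ is split, an idle robot stands at $\ell$. So $\ell$ has no untraversed edge, and $m\le a_\ell-1$ by (2). The subtrees of the discarded children are explored, by (F1).

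When $\ell$ is removed, its only robot is idle. By (2), either $T_\ell$ contains no robot, or its only robot is idle at $\ell$. In both cases $T_\ell$ is explored, by (F1). This preserves (1). ∎

**Lemma 3.2.** *The targets travel at most three times the cost of the game.*

*Proof.* Splits do not move targets. A reassignment moves a target along board edges of length at least $1/2$, so by at most twice its cost.

It remains to count the unit steps made by targets when a leaf reaches length $1$. Let $Q=\sum_{\ell:\,d_\ell<1}a_\ell d_\ell$, over leaves. Each such step lowers $Q$ by one, and every increase of $Q$ is at most the cost of the corresponding operation. ∎

*Proof of Theorem 1.1.* Let $\bar s=\sigma(D+1)$ and $\Gamma=w(D+1)\sqrt{\bar s}$. Every completed round has at least $k/2$ moves, so the game ends in some finite round $t^*$. The idle robots of the completed rounds number at most
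$$k\sum_{t\ge1}\min\{1,\Gamma^2/t^2\}=O(k\Gamma).$$

At every turn we have $I>\varepsilon k$. Using $\bar s/\sigma(G)\le(D+1)/G$, and the fact that an elongation at most doubles $G$, we get throughout each elongation
$$\ln(ek/I)\le C+2\ln(2+t^*/\Gamma)+3\ln\frac{D+1}G .$$
The last logarithm has mean $1$ for $G$ uniform in $[0,D+1]$. Theorem 2.1, Jensen's inequality, (F2) and Lemma 3.2 therefore give
$$t^*\le\frac{2n}k+C\,\Gamma\sqrt{\min\{\bar s,\ \ln(2+t^*/\Gamma)\}}.$$
This forces $t^*/\Gamma\le C(1+n/(k\Gamma))$. Substitute this back into the right side, and add $D$ rounds for the return to the root. ∎

## 4 Lower bounds

### 4.1 Request sequences

A *request sequence of depth $L$* is a finitely supported random sequence $S_0,\dots,S_N$ of nonempty antichains in a rooted tree of depth $L$ with unit edges. We require that:

- $S_0$ consists of the root, and $S_N$ consists of one vertex at depth $L$, the *exit*;
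- each vertex of $S_{i+1}$ is at or below a vertex of $S_i$;
- the tree is the union of the paths from the root to the requested vertices.

The *size* is the largest possible number of vertices. At step $i$, a *walker* learns $S_i$ and the paths leading to it, and must move to a vertex of $S_i$. The *value* is the least expected distance travelled by a walker. Private randomness does not help the walker. Attaching an independent copy at the exit adds depths and values.

**Lemma 4.1.** *Let $b\ge b_0$, a large absolute constant. From a sequence of depth $L$, size $Z$ and value $V\ge L\ln b$, one can build a sequence of depth $4L$, size at most $4bZ$ and value at least $4V+c\sqrt{VL\ln b}$.*

*Proof.* *Chunks.* For $p\in S_i$, let $V_i(p)$ be the least expected future cost from $p$, given the history. Set
$$R_i=\min_{p\in S_i}V_i(p),\qquad\Phi_i(p)=V_i(p)-R_i,\qquad c_i=R_i-\mathbb E[R_{i+1}\mid S_0,\dots,S_i].$$
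The tree has diameter at most $2L$ and $V_i$ is $1$-Lipschitz, so $\Phi_i$ and $c_i$ lie in $[0,2L]$. Also $\mathbb E\sum_ic_i=V$. For every walker, the process
$$\text{cost up to step }i\;+\;\Phi_i(\text{position})\;-\sum_{j<i}c_j\tag{7}$$
is a submartingale.

Cut the sequence into *chunks*. A chunk ends as soon as its weight $\sum c_i$ reaches $L$, or when the sequence ends. Weights are at most $3L$. Let $\omega$ be the expected weight of a chunk, conditioned on the history at its start.

Call a chunk *cheap* if $\omega<L/2$. A cheap chunk is the last one with conditional probability above $1/2$, so the expected number of cheap chunks is at most two. Hence the other chunks have expected total $\omega$ at least $V-L$.

*Construction.* Start $b$ branches at a common root. First run three consecutive independent copies of the sequence, identically and simultaneously in all branches. Folding the branches onto one shows that this costs at least $3V$. From now on, changing branch costs at least $6L$.

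Each branch then gets its own independent copy, and the request is the union of the branches' current requests. The copies race in rounds, as follows.

- In each round, each branch independently runs its next chunk with probability $L/(4\omega)\in[1/12,1/2]$.
- Cheap chunks are run without delay, between rounds.
- Chunks are run one at a time.
- A branch that finishes is dropped from the request, unless it is the last one left.

Rounds in which nothing is run add no request, so the resulting sequence is finitely supported.

*Value.* Let $\Phi$ be the potential of the walker in its current branch. Consider a round that the walker starts in branch $\beta$.

If $\beta$ does not run, then the cost plus the change in $\Phi$ is nonnegative. This follows from the Lipschitz property if the walker stays in $\beta$, and from $6L\ge2L$ if it leaves.

If $\beta$ runs, the same quantity has expectation at least $\omega$. To see this, apply (7) to a shadow walker that copies ours until ours leaves $\beta$, and then moves to a minimizer of $\Phi$ in $\beta$ and stops. On leaving, our walker pays at least $4L$ more than its shadow, which covers the unserved weight of the chunk.

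So each round contributes at least $L/4$ in expectation. By the same argument, cheap chunks contribute a nonnegative amount. The potential is zero at the start and at the end of the race.

The race lasts $\max_\beta\Theta_\beta$ rounds, where the $\Theta_\beta$ are independent and identically distributed. Given the copy in branch $\beta$, the variable $\Theta_\beta$ is a sum of independent geometric variables with parameters in $[1/12,1/2]$. Its mean is $\bar\mu\ge4(V-L)/L\ge\ln b$. By Lemma A.2, the value is at least
$$3V+\tfrac L4\big(\bar\mu+c\sqrt{\bar\mu\ln b}\big)\ge4V-L+c\sqrt{VL\ln b}.$$
For large $b_0$, the last term absorbs $-L$. ∎

### 4.2 From request sequences to exploration

**Lemma 4.2.** *Suppose a request sequence has depth $L$, size $Z$ and value $V$. For every randomized algorithm, some tree of depth $L+2$ satisfies $\mathbb E\,\mathtt{Runtime}\ge2n/k+V-(2Z+3)/k$.*

*Proof.* Let $K\to\infty$. Draw the sequence, and call its tree the *skeleton*. Give each skeleton vertex $u$ exactly $2K^N+Z$ children, in uniformly random order:

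- its skeleton children;
- for each $i\ge1$ with $u\in S_i$, exactly $K^{N+1-i}$ *items of rank $i$*, each a vertex carrying $m_i$ pendant leaves;
- plain leaves for the rest.

Here $m_0=0$ and $m_i=Kn_i$, where $n_i$ is a fixed upper bound on the number of edges other than the pendant edges of items of rank at least $i$. Call the resulting tree $T$.

Let $T^{(i)}$ be obtained from $T$ by turning into plain leaves all items of rank above $i$ and all skeleton children of vertices in $S_i$. The trees $T^{(1)},T^{(2)},\dots$ can be generated online from $S_1,S_2,\dots$, by placing new children at random among the current plain leaves.

Each robot defines a walker. At step $i$, run the algorithm on $T^{(i)}$, with the same coins for all $i$. Take the first round in $(m_{i-1},m_i]$ after which all robots are inside rank-$i$ items. The walker moves to the vertex of $S_i$ that carries its robot's item. If there is no such round, it moves anywhere in $S_i$.

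Let $X=k\cdot\mathtt{Runtime}-2(n-1)$ on $T$. It counts the idle steps and the traversals of each edge beyond the second. We may assume $\mathbb EX\le kV$, as otherwise we are done. Then $X\le\sqrt K$ with probability $1-o(1)$. Fix $i$. On this event, the following hold.

*Few rank-$i$ items are visited by round $m_i$.* At most $k$ of them are finished, and at most $k$ contain a robot. Every other visited one must be entered again, which adds $2$ to $X$. So at most $\sqrt K$ are visited.

*The runs on $T$ and $T^{(i)}$ agree up to round $m_i$, except with probability $o(1)$.* At each $u\in S_i$, the types of the children are discovered in uniformly random order. Rank-$i$ items outnumber higher items and skeleton children by a factor at least $K/(Z+2)$. So with probability $1-o(1)$, neither is met before more than $\sqrt K$ rank-$i$ items.

*The round sought by the walkers exists.* Exploring $T$ takes more than $m_i$ rounds. Up to round $m_i$, at most $2n_i+X<m_i-m_{i-1}$ robot steps end outside the rank-$i$ items.

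So with probability $1-o(1)$, each robot crosses skeleton edges at least as often as its walker does. The walkers' costs are bounded independently of $K$, and hence $\mathbb EX\ge kV-2Z-o(1)$. Some outcome of $T$ does at least as well as this average. ∎

*Proof of Theorem 1.2.* Start from a star with $b$ leaves. Request all of them, then drop them in random order until one is left. This sequence has depth $1$, size at most $2b$, and value at least $\sum_{i=2}^b2/i\ge\ln b$.

Apply Lemma 4.1 $J$ times. The value per unit depth obeys $W_{j+1}\ge W_j+c\sqrt{W_j\ln b}$, so $W_J\ge c(J+1)^2\ln b$. The depth is $4^J$ and the size is at most $2\cdot4^Jb^{J+1}$.

Take the largest $J$ with $4^J\le D-2$ and $b_0^{J+1}\le k$, and let $b=\lfloor k^{1/(J+1)}\rfloor$. Then $W_J\ge c\ln k\ln\min\{k,D\}$. Concatenate $\lfloor(D-2)/4^J\rfloor$ copies and append a path to reach depth $D-2$. The value is at least $cW_JD$ and the size is $O(kD)$. Lemma 4.2 concludes the proof for large $k$. ∎

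### 4.3 Timed sequences

The trees above are enormous. To control $n$, we run the branches of the race at nearly equal speeds, in real time.

A *timed sequence* of integer duration $\tau$ is a finitely supported random rooted tree with nonnegative edge lengths. Each vertex $u$ is *active* during an interval $[\alpha_u,\beta_u)\subseteq[0,\tau]$, possibly empty. The root's interval starts at $0$, and a child's interval starts when its parent's ends. A designated *exit* has $\beta_u=\tau$.

At time $t$, a *runner* knows the history so far and is confined to the part of the tree spanned by the vertices with $\alpha_u\le t$. It moves at speed at most $1$. Its *waste* is the time it spends away from active vertices.

Timed sequences are concatenated using edges of length zero. Retracting a runner onto one copy shows that lower bounds on expected waste apply to that copy conditionally on the past.

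Fix $0<\theta\le1/2$. Let $\xi_1,\xi_2,\dots$ be independent uniform signs, and define
$$r_j(\lambda)=\mathbb E\min\Big\{\tfrac12,\ \lambda\prod_{i\le j}(1+\theta\xi_i)\Big\}.$$
Each $r_j$ is $1$-Lipschitz. Define also $W_0=1$ and
$$m_j=\lfloor2\theta W_j\rfloor+1,\qquad W_{j+1}=W_j\Big(1-\frac{\theta\,\mathbb E|\xi_1+\dots+\xi_{m_j}|}{3m_j}\Big)^{-1}.$$

**Lemma 4.3.** *For all $j\ge0$ and $\lambda,\zeta>0$, there is a timed sequence, of some duration $\tau$, such that:*

- *its total length is $2^j\lambda\tau$;*
- *the expected depth of its exit is within $\zeta\tau$ of $\lambda\tau/W_j$;*
- *every runner has expected waste at least $(r_j(\lambda)-\zeta)\tau$.*

*Proof.* For $j=0$, take one edge of length $\lambda$, with its endpoints active on $[0,\frac12)$ and $[\frac12,1)$.

For the inductive step, take level-$j$ sequences for $\lambda(1+\theta)$ and $\lambda(1-\theta)$, called *fast* and *slow*, with an error $\zeta'\ll\zeta$. Let $\mu$ bound their durations, and let $\Lambda$ be a very large common multiple of these durations. A *block* is a concatenation of independent copies of one kind, of total duration $\Lambda$. Write $m=m_j$.

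Two branches leave the root. They first run $m$ fast and $m$ slow blocks, identically in both branches. Then come $m$ *contested* periods. In each, a fresh coin gives a fast block to one branch and a slow block to the other. The exit is the shallower of the two final exits.

The total length is as claimed. By the law of large numbers, up to $O(m\zeta')+o(1)$ as $\Lambda\to\infty$, the expected exit depth divided by $\Lambda$ is
$$\frac\lambda{W_j}\big(3m-\theta\,\mathbb E|\xi_1+\dots+\xi_m|\big)=\frac{3m\lambda}{W_{j+1}}.$$

Let $r_\pm=r_j(\lambda(1\pm\theta))-\zeta'$. Their average is $r_{j+1}(\lambda)-\zeta'$. By folding, the first $2m$ periods waste at least this average rate.

Let $H$ be the depth reached after these periods. Since $m>2\theta W_j$, with probability $1-o(1)$ we have
$$(H-2\mu)/2\ge2\theta\lambda\Lambda\ge|r_+-r_-|\Lambda.\tag{8}$$
Assume (8) and consider a contested period. By symmetry, suppose the runner starts it in the left branch or at the root. Let $r_L,r_R$ be the rates that the coin gives to the two branches.

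Call a copy *attended* if, when it starts, the runner is in its branch at depth at least $H-\mu$. Throughout an attended copy, the runner stays in that branch at depth at least $H-2\mu$. So the inductive bound on waste applies to that copy.

Let $t_L$ and $t_R$ be the total durations of attended copies on each side, and let $t_0=\Lambda-t_L-t_R$. Outside attended copies, the runner has depth less than $H$, so all of $t_0$ is waste. If $t_R>0$, the runner has passed through the root, so $t_0\ge H-2\mu$. Since $r_L\le1/2$, (8) gives in all cases
$$r_Lt_L+r_Rt_R+t_0\ge r_L\Lambda.$$
The runner's side was fixed before the coin was tossed. Averaging over the coin gives the rate $(r_++r_-)/2$. ∎

**Lemma 4.4.** *If $J$ is large and $J^{-1/2}\le\theta\le1/2$, then $W_J\ge\theta J^2/1600$. Moreover, $r_J(\lambda)\ge\lambda/2$ for $\lambda=e^{-J\theta^2}$.*

*Proof.* Let $Y_j=\theta W_j$. Since $\mathbb E|\xi_1+\dots+\xi_m|\ge\sqrt{m/2}$,
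$$Y_{j+1}\ge Y_j\Big(1+\frac\theta{9\sqrt{\max\{1,Y_j\}}}\Big).$$
So $Y_j$ reaches $1$ within $10\theta^{-1}\ln(1/\theta)+1\le J/2$ steps. Afterwards, $\sqrt{Y_j}$ gains at least $\theta/20$ per step. This proves the first claim.

For the second, $\min\{1/2,t\}\ge t-t^2/2$ gives $r_J(\lambda)\ge\lambda-\lambda^2(1+\theta^2)^J/2$. ∎

### 4.4 From timed sequences to exploration

*Proof of Theorem 1.3.* Set
$$J=\lfloor\ln k\rfloor,\qquad\eta=\min\Big\{\frac J4,\ \max\Big\{1,\ \frac12\ln\frac{\nu}{\ln^{3/2}k}\Big\}\Big\},\qquad\theta=\sqrt{\eta/J},\qquad\lambda=e^{-\eta}.$$
Concatenate many copies of the level-$J$ sequence, with $\zeta$ small. The result has some duration $\tau$ and total length $2^J\lambda\tau$. Every runner has expected waste at least $0.45\lambda\tau$. With probability at least $1-\lambda/10$, the whole tree has depth at most $2\lambda\tau/W_J$.

Define the scale $R$ by $D=4800\,R\lambda\tau/(\theta J^2)$. Thus $R\to\infty$ as $D\to\infty$. We build a tree against the deterministic algorithm, identifying round $t$ with time $t/R$.

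An edge of length $d$ becomes a path of $\lceil Rd\rceil+1$ edges. A vertex $u$ becomes a chain, built as follows.

- A chain vertex first visited before round $R\beta_u$ is a *hub* and gets $k\lceil\sqrt R\rceil$ children. All of them are leaves except the last one visited (ties are broken arbitrarily), which is the next chain vertex.
- A chain vertex first visited at or after round $R\beta_u$ ends the chain. The paths to the children of $u$ start there.

Passing a hub takes at least $\sqrt R$ rounds, so each chain has $O(\sqrt R)$ vertices. In this proof, asymptotic notation refers to $R\to\infty$ with everything else fixed. The exit's chain forces $\mathtt{Runtime}\ge R\tau$.

Contract each chain with its leaves to a point, and rescale. Every robot becomes a runner. Let $\bar X\le\tau$ be the average waste of these $k$ runners.

Consider the leaves of the chain of $u$, excluding those of its last hub. All of them are visited before round $R\beta_u$, and all but at most $k$ are also left before that round. During both traversals of such a leaf edge, the runner is at the active vertex $u$. Hence
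$$2n\le kR(\tau-\bar X)+2R\cdot2^J\lambda\tau+o(R).\tag{9}$$

Some outcome has $\bar X\ge\lambda\tau/3$ and satisfies the depth bound. Fix it. By Lemma 4.4, the constructed tree has depth at most $2R\lambda\tau/W_J+o(R)\le D$. Since $2^J\le k^{0.7}$, inequality (9) gives, for large $k$,
$$\mathtt{Runtime}-\frac{2n}k\ge\frac{R\lambda\tau}4=c\,\theta J^2D=c\,J^{3/2}\sqrt\eta\,D.$$
It also gives
$$\frac n{kD}\le\frac{R\tau}D=\frac{J^{3/2}\sqrt\eta\,e^{\eta}}{4800}\le\nu.\qquad∎$$

## A Calculations used in Sections 2 and 4

**Lemma A.1.** *Consider a random root-to-leaf path in a finite tree. Suppose every path has at most $N$ internal vertices and every leaf has probability at least $e^{-w}$. Let $M$ be a $[0,1]$-valued martingale along the path, starting at $M_0>0$. Its expected total variation is at most*
$$M_0\min\Big\{2N,\ 5\sqrt{\min\{N,w\}\ln(1/M_0)}\Big\}.$$

*Proof.* Let $x$ be the law of the path and $\pi^u$ its transition law at $u$. The tilted law $x'_u=x_uM_u/M_0$ has transitions $\pi'^u_v=\pi^u_vM_v/M_u$. The expected variation equals
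$$M_0\sum_ux'_u\|\pi'^u-\pi^u\|_1,$$
summed over internal vertices. This is at most $2NM_0$.

Put $K_u=\mathrm{KL}(\pi'^u\|\pi^u)$ and $E_u=\sum_v\pi'^u_v\ln(1/\pi^u_v)$. By the chain rule,
$$\sum_ux'_uK_u=\sum_\ell x'_\ell\ln\frac{M_\ell}{M_0}\le\ln\frac1{M_0},\qquad\sum_ux'_uE_u=\sum_\ell x'_\ell\ln\frac1{x_\ell}\le w.$$

Call all children of $u$ *light*, except one that maximizes $\pi^u$. Let $q_u=\sum_{v\text{ light}}(\pi^u_v+\pi'^u_v)$. We have $1-\max_v\pi^u_v\le E_u$, and light children have $\pi^u_v\le1/2$. Hence $q_u\le\min\{2,\frac52E_u\}$, and $\sum_ux'_uq_u\le\frac52\min\{N,w\}$.

Cauchy–Schwarz and the inequality $\sum_v(\sqrt{\pi'^u_v}-\sqrt{\pi^u_v})^2\le K_u$ give
$$\|\pi'^u-\pi^u\|_1\le2\sum_{v\text{ light}}|\pi'^u_v-\pi^u_v|\le2\sqrt{2K_uq_u}.$$
A second application of Cauchy–Schwarz, over $u$ with weights $x'_u$, finishes the proof. ∎

**Lemma A.2.** *Let $\Theta_1,\dots,\Theta_b$ be independent copies of a variable $\Theta$. Suppose that, given some auxiliary randomness, $\Theta$ is a sum of independent geometric variables with parameters in $[1/12,1/2]$. If $b$ is large and $\bar\mu=\mathbb E\Theta\ge\ln b$, then $\mathbb E\max_\beta\Theta_\beta\ge\bar\mu+c\sqrt{\bar\mu\ln b}$.*

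*Proof.* Let $\mu_\beta$ be the conditional mean of $\Theta_\beta$, and let $x$ be a median of $\mu_\beta$. Put $g=c_1\sqrt{\bar\mu\ln b}$, for a small constant $c_1\le1$ fixed below.

If $x\le\bar\mu-g/2$, then by Jensen's inequality
$$\mathbb E\max_\beta\Theta_\beta\ge\bar\mu+\mathbb E(\mu_2-\mu_1)^+\ge\bar\mu+\tfrac12(\bar\mu-x)\ge\bar\mu+g/4.$$

Otherwise $x>\bar\mu-g/2\ge\bar\mu/2$. Condition on auxiliary randomness for which $\mu_\beta\ge x$. The sum then has at least $\bar\mu/24$ terms. Divide them into $q=\lfloor c_2\ln b\rfloor$ nearly equal groups, for a small constant $c_2$.

A centered sum of $t$ such terms has second moment of order $t$ and fourth moment $O(t^2)$. By the Hölder and Paley–Zygmund inequalities, it exceeds $c_3\sqrt t$ with probability at least $c_3$, for an absolute constant $c_3$. For small $c_2$, all groups do so with probability at least $c_3^q\ge b^{-1/2}$. For small $c_1$, this implies $\Theta_\beta\ge x+g\ge\bar\mu+g/2$.

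So for large $b$, with probability at least $1/2$, one of $\Theta_2,\dots,\Theta_b$ is at least $\bar\mu+g/2$. This event is independent of $\Theta_1$, and therefore
$$\mathbb E\max_\beta\Theta_\beta\ge\bar\mu+\tfrac12\,\mathbb E(\bar\mu+g/2-\Theta_1)^+\ge\bar\mu+g/4.\qquad∎$$
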